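\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\dd}{\mathrm d}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Res}{\operatorname*{Res}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{\sc Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{\sc Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\title[Spherical rank rigidity]{Spherical Rank Rigidity for Positively Curved Manifolds with Nontrivial Second Homotopy Group}
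\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Complete Riemannian manifolds with $\sec\geq1$ and positive spherical rank are conjectured to be locally symmetric. The conjecture is proved, with no further assumption on the rank or the curvature, whenever $\pi_2\neq0$. In dimensions above two, such a manifold is covered by a Fubini--Study complex projective space. This includes all K\"ahler and symplectic manifolds. In a dimension not divisible by four, a counterexample would have to be covered by a topological sphere with all geodesics of length $\pi$ and some curvature at least $9$.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a complete Riemannian $d$-manifold whose sectional curvatures are bounded on one side by $\epsilon\in\{-1,0,1\}$. The \emph{rank} of a geodesic is the dimension of the space of parallel normal fields that make curvature $\epsilon$ with it at all times. The least rank of a geodesic is the \emph{hyperbolic}, \emph{Euclidean} or \emph{spherical rank} of $M$, depending on $\epsilon$.

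When $\epsilon$ is an upper bound, a closed, locally irreducible manifold of positive rank is locally symmetric. This is due to Ballmann and Burns--Spatzier for $\epsilon=0$ \cite{Ba,BS}, to Hamenst\"adt for $\epsilon=-1$ \cite{Ha}, and to Shankar--Spatzier--Wilking for $\epsilon=1$ \cite{SSW}.

Lower bounds are harder. Rigidity fails for $\sec\geq0$ \cite{SpSt}, and it holds for closed manifolds with $-1\leq\sec\leq-\frac14$ \cite{CNS}. For $\sec\geq1$, Schmidt, Shankar and Spatzier conjecture that positive spherical rank implies local symmetry \cite{SSS}. They verify this when the rank is at least $d-2$ and, in addition, $d$ is odd, or $M$ is a sphere with $d\neq6$, or $M$ is K\"ahler, or the Raki\'c duality principle holds. Lin treats dimension three without a curvature bound \cite{Lin}.

All of these results for $\sec\geq1$ assume that at most one normal direction along a geodesic fails to contribute to the rank. The main theorem below assumes only that one direction does contribute.

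\begin{mainthm}\label{A}
Let $M$ be a complete Riemannian $d$-manifold with $d\geq3$, $\sec\geq1$, and positive spherical rank. If $\pi_2(M)\neq0$, then $d$ is even and the universal cover of $M$ is isometric to $\CP^{d/2}$ with holomorphic curvature $4$.
\end{mainthm}

The conjecture is not settled here in full. The next theorem describes what is left.

\begin{mainthm}\label{B}
Let $M$ be a complete, simply connected Riemannian $d$-manifold with $\sec\geq1$ and positive spherical rank. If $M$ is not symmetric, then its geodesic flow has $2\pi$ as a period, its spherical rank is less than $d-2$, and one of the following holds:
\begin{enumerate}
\item $M$ has the integral cohomology ring of $\HP^m$ with $m\geq2$, or of the Cayley plane.
\item $M$ is homeomorphic to a sphere, its prime geodesics all have length $\pi$, and some sectional curvature is at least $9$.
\end{enumerate}
\end{mainthm}

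A closed symplectic manifold of positive curvature is simply connected by Synge's theorem, and it has $b_2\neq0$. Thus Theorem \ref{A} gives:

\begin{maincor}
A complete Riemannian manifold with $d\geq4$, $\sec\geq1$, and positive spherical rank that admits a symplectic form is isometric to $\CP^{d/2}$ with holomorphic curvature $4$. In particular, this applies to K\"ahler manifolds.
\end{maincor}

Theorem \ref{B} gives:

\begin{maincor}
In dimensions not divisible by four, the conjecture holds for manifolds not covered by a topological sphere, and for all manifolds with $\sec<9$.
\end{maincor}

No local argument can prove Theorem \ref{A}. Consider a circle action on the unit sphere $S^{2m+1}$ generated by an invertible skew-symmetric matrix $G$. The quotient is a weighted projective space with $\sec\geq1$. Its geodesics lift to horizontal great circles $\cos(t)y+\sin(t)v$. By O'Neill's formulas, each constant vector orthogonal to $y,v,Gy,Gv$ projects to a parallel field of curvature one. These orbifolds therefore have spherical rank at least $d-2$, and in general they are not locally symmetric. The proof has to use the absence of singular points, and it does so through the free loop space, as in Wilking's work on Hopf fibrations \cite{Wi}.

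The argument has three steps. Section \ref{sec:per} shows that every geodesic is closed. The fibers of $\exp_p$ on the sphere of radius $\pi$ turn out to be locally great spheres. Great sphere fibrations play the same role in \cite{SSW}, and the conormal description used here appears for fold caustics in \cite{SU}. When $\sec\geq1$, the conjugate point at $\pi$ need not be the first one and its multiplicity may jump. A minimization argument gets around this.

Section \ref{sec:zoll} shows that if $\pi_2(M)\neq0$, then all prime geodesics have the same length and Morse index one. This is an instance of Berger's conjecture, proved for spheres by Gromoll--Grove \cite{GG1} and Radeschi--Wilking \cite{RW}, and in dimension three in a recent preprint of Dittmer \cite{Di}. The top homology class of a sublevel set in the universal cover of the loop space is identified with a rational function, which is then computed explicitly. Suppose that the shortest geodesic is too short. Then a suitable prime divides the denominators of this function to an odd power, whereas reversal of geodesics forces the power to be even. Representing equivariant classes on the covered loop space by functions on which the deck group acts by shifts is an idea of Givental \cite{Gi}. The vanishing of twisted loop space homology is used in \cite{AFO}. The count of poles is the classical Wronskian argument from Hermite--Pad\'e approximation.

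Once the index is one, the bound $\sec\geq1$ raises the rank from one to $d-2$. Section \ref{sec:corank} classifies manifolds of that rank, without the additional hypotheses of \cite{SSS}. The second Bianchi identity is used as in \cite{TV} to produce a function that satisfies $f'''+4f'=0$ along geodesics, an equation familiar from \cite{Ta}. Diameter rigidity then applies. Theorems \ref{A} and \ref{B} are proved in Section \ref{sec:proofs}.

\section{Notation and Preliminaries}\label{sec:prelim}

Manifolds are smooth, connected and complete unless stated otherwise. The curvature tensor is $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$, and $R(X,Y,Z,W)=\langle R(X,Y)Z,W\rangle$. Write $SM$ for the unit tangent bundle, $\phi_t$ for the geodesic flow, $\gamma_v$ for the geodesic with initial velocity $v\in SM$, and $P_t$ for parallel translation along it.

\subsection{The spherical distribution.}
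Assume $\sec\geq1$. A unit vector $w\perp v$ satisfies $\sec(v,w)=1$ if and only if it lies in
\[
E_v=\{w\in v^\perp\mid R(w,v)v=w\}.
\]
The rank of $\gamma_v$ is the dimension of
\[
D_v=\{w\in v^\perp\mid P_tw\in E_{\dot\gamma_v(t)}\text{ for all }t\in\R\}.
\]
Note that $D_v=D_{-v}$, and that $\sin(t)P_tw$ is a Jacobi field for each $w\in D_v$.

The following statement combines Theorems A and B of \cite{SSS} with the proof of item (3) of the latter. It relies on work of Hangan and Lutz \cite{HL}.

\begin{theorem}[Schmidt--Shankar--Spatzier]\label{sss}
Suppose that $d\geq3$, $\sec\geq1$, $\sec\not\equiv1$, and that the spherical rank is at least $d-2$. Then $d$ is even, and there is a smooth field of projective classes $[A_p]$ of invertible skew-symmetric maps of $T_pM$ such that $D_v=E_v=\{v,A_pv\}^\perp$ for all $v\in S_pM$.
\end{theorem}

The next statement is a special case of the diameter sphere and rigidity theorems \cite{GS,GG2}.

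\begin{theorem}[Grove--Shiohama, Gromoll--Grove]\label{diameter}
If $M$ is simply connected with $d\geq4$, $b_2(M)\neq0$, $\sec\geq1$ and $\diam M\geq\pi/2$, then $M$ is isometric to $\CP^{d/2}$ with holomorphic curvature $4$.
\end{theorem}

\subsection{Closed geodesics.}
Let $\Lambda$ be the space of $H^1$ loops $\R/\Z\to M$, with energy $E(c)=\int_0^1|\dot c|^2$. Identify $M$ with the constant loops. The group $O(2)$ acts on $\Lambda$ by the rotations $S^1$ and the reversal $\iota$.

\begin{theorem}\label{besse}
Let $M$ be closed and simply connected, with all geodesics closed.
\begin{enumerate}
\item The geodesics have a common period, and $M$ has the integral cohomology ring of a compact rank one symmetric space \cite{Wa,Be,Mc}.
\item $E$ is a Morse--Bott function. The closed geodesics of length $\ell$ form a critical manifold diffeomorphic to $\Fix(\phi_\ell)$, and all their indices are congruent to $d+1$ modulo $2$ \cite{Wi}.
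\item The negative bundle is orientable along a loop in a critical manifold if the holonomies of these geodesics form a null-homotopic loop in $SO(d)$ \cite{RW}.
\item $E$ is perfect for $H^*_{S^1}(\Lambda,M;\Q)$, and this group vanishes in degrees congruent to $d$ modulo $2$ \cite{RW}.
\item If $M$ is a topological sphere and $d\geq4$, then all prime geodesics have the same length \cite{RW}.
\end{enumerate}
\end{theorem}

The following is a standard consequence of Bott's iteration theory \cite{Bo}.

\begin{lemma}\label{bott}
Let $\gamma$ be a closed geodesic whose linearized Poincar\'e map $\mathsf P$ has finite order, and let $\hat\imath=\lim_k\ind(\gamma^k)/k$. Then $\hat\imath\leq\ind(\gamma)+d-1$, with equality only if $\mathsf P=\Id$.
\end{lemma}

\begin{proof}
Let $\ell$ be the length of $\gamma$. Let $I(\theta)$ be the index of the index form on complex normal fields with $Y(\ell)=e^{i\theta}Y(0)$. By \cite{Bo}, $\hat\imath$ is the mean value of $I$. The fields vanishing at both ends have codimension $d-1$ in each of these spaces, so $I(\theta)\leq\ind(\gamma)+d-1$.

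The substitution $Y=e^{i\theta t/\ell}Y_0$ transfers all the forms to the space of periodic fields. At $\theta=0$ the null space is $\ker(\mathsf P-\Id)\otimes\mathbb C$. On it, the $\theta$-derivative of the form is a nonzero multiple of the Hermitian form associated with the symplectic pairing of Jacobi fields. Since $\mathsf P$ has finite order, its fixed space is symplectic. Hence this Hermitian form is nondegenerate and has signature zero. Therefore $I(\theta)=\ind(\gamma)+\frac12\dim\ker(\mathsf P-\Id)$ for small $\theta\neq0$. Equality in the lemma forces $\dim\ker(\mathsf P-\Id)=2(d-1)$.
\end{proof}

\section{Periodicity of the geodesic flow}\label{sec:per}

Throughout this section $M$ has $\sec\geq1$ and positive spherical rank. Define
\[
\Phi:SM\to M\times M,\qquad\Phi(v)=(\gamma_v(0),\gamma_v(\pi)).
\]
The kernel $K_v$ of $\dd\Phi_v$ is tangent to the unit sphere containing $v$. It consists of the initial derivatives of the normal Jacobi fields that vanish at $0$ and $\pi$. In particular,
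\begin{equation}\label{common}
0\neq D_v\subset K_v\cap K_{-v}.
\end{equation}
The function $\kappa(v)=\dim K_v$ is upper semicontinuous.

\begin{lemma}\label{circle}
Let $U\subset SM$ be an open set on which $\kappa$ is constant. Let $v\in U$, let $w\in K_v$ be a unit vector, and put $c(s)=\cos(s)v+\sin(s)w$. If $s_0>0$ and $c([0,s_0))\subset U$, then $\Phi\circ c$ is constant on $[0,s_0]$ and $\kappa(c(s_0))=\kappa(v)$.
\end{lemma}

\begin{proof}
The map $\Psi(u)=(-u,\dot\gamma_u(\pi))$ embeds $SM$ in $T(M\times M)$ and covers $\Phi$. By the constant rank theorem, each $u\in U$ has a neighborhood $U_u$ that $\Phi$ submerses onto a submanifold $Z_u$ of codimension $\kappa+1$. Let $\mathcal N(Z_u)$ be the bundle of normal vectors to $Z_u$ of length $\sqrt2$. All the geodesic segments involved have length $\pi$, so the first variation formula gives $\Psi(U_u)\subset\mathcal N(Z_u)$. Both manifolds have dimension $2d-1$. Hence $\Psi(U_u)$ is open in $\mathcal N(Z_u)$.

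Put $Z=Z_v$ and $z=\Phi(v)$. On the normal space of $Z$ at $z$, the quadratic form $(\xi_1,\xi_2)\mapsto|\xi_1|^2-|\xi_2|^2$ vanishes on an open cone, hence identically. The normal space is therefore the graph of a linear isometry. It follows that $(\xi_1,\xi_2)\mapsto-\xi_1$ maps the fiber of $\mathcal N(Z)$ over $z$ onto a great sphere through $v$, whose tangent space at $v$ is $K_v$. Let $\hat c$ be the lift of $c$ to this fiber.

Let $I$ be the set of $s\in[0,s_0)$ such that $\Psi(SM)$ and $\mathcal N(Z)$ have the same germ at $\hat c(s)$. For such $s$ one has $\hat c(s)=\Psi(c(s))$. The set $I$ is open and contains $0$. Suppose that $s<s_0$ is a limit of points $s'\in I$. Then $\hat c(s)=\Psi(c(s))$, and for $s'$ near $s$ the bundles $\mathcal N(Z)$ and $\mathcal N(Z_{c(s)})$ have the same germ at $\hat c(s')$. Projecting to $M\times M$ shows that $Z$ and $Z_{c(s)}$ have the same germ at $z$. Thus $s\in I$, and $I=[0,s_0)$.

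By continuity, $\Psi(SM)$ and $\mathcal N(Z)$ both pass through $\hat c(s_0)$ and have the same tangent space there. Hence $\Phi(c(s_0))=z$, and $\dd\Phi_{c(s_0)}$ has rank $\dim Z$.
\end{proof}

\begin{proposition}\label{periodic}
$\phi_{2\pi}=\Id$.
\end{proposition}

\begin{proof}
It suffices to show that the open set $Y=\{v\in SM\mid\gamma_v(\pi)\neq\gamma_{-v}(\pi)\}$ is empty, since then $\gamma(t+\pi)=\gamma(t-\pi)$ for every geodesic $\gamma$ and every $t$.

Suppose that $Y\neq\emptyset$, and let $Y_0\subset Y$ be the set where $\kappa(v)+\kappa(-v)$ attains its minimum over $Y$. By semicontinuity, $Y_0$ is open and both summands are locally constant on it. Let $U$ be a component of $Y_0$. Choose $v\in U$ and a unit vector $w\in D_v$, and put $c(s)=\cos(s)v+\sin(s)w$.

Suppose that $c$ first leaves $U$ at time $s_0$. By \eqref{common}, Lemma \ref{circle} applies both to $c$ in $U$ and to $-c$ in $-U$. The two points $\gamma_{\pm c(s)}(\pi)$ and the two numbers $\kappa(\pm c(s))$ are therefore constant on $[0,s_0]$. Hence $c(s_0)\in Y_0$, and so $c(s_0)\in U$, which is absurd. Thus $c$ stays in $U$. Lemma \ref{circle} now gives $\Phi(v)=\Phi(c(\pi))=\Phi(-v)$, contradicting $v\in Y$.
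\end{proof}

\section{Lengths of closed geodesics}\label{sec:zoll}

This section proves the following proposition. No curvature assumption is used.

\begin{proposition}\label{zoll}
Let $M$ be closed and simply connected, with all geodesics closed and $H^*(M;\Z)=\Z[x]/(x^{m+1})$, where $\deg x=2$ and $m\geq2$. Then all prime geodesics have the same length and have index one.
\end{proposition}

\begin{convention}
The metric is scaled so that $\phi_1=\Id$. Coefficients are integral unless indicated, $e$ is a generator of $H^2_{S^1}(\mathrm{pt})$, and $p$ denotes a prime number.
\end{convention}

Let $\Delta$ be the number of conjugate points, counted with multiplicity, at times in $(0,1]$ along a unit speed geodesic. The multiplicity at time $1$ is always $2m-1$, so $\Delta$ does not depend on the geodesic. By periodicity there are $N\Delta$ conjugate points in $(0,N]$ for each integer $N>0$. A closed geodesic of length $\ell$ therefore has mean index $\hat\imath=\ell\Delta$.

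Let $L<L'$ be the two smallest lengths of closed geodesics, iterates included. The main task is to prove that $L\Delta\geq2m$.

\subsection{The universal cover of the loop space.}
Let $\Sigma\to M$ be the circle bundle with Euler class $x$. Its total space is a homotopy $(2m+1)$-sphere. The loop space $\Lambda\Sigma$ is a principal $\Lambda S^1$-bundle over $\Lambda$. If $\Lambda_0S^1$ is the group of null-homotopic loops in $S^1$, then
\[
\tilde\Lambda=\Lambda\Sigma/\Lambda_0S^1
\]
is the universal cover of $\Lambda$. Its deck group is infinite cyclic, generated by multiplication $T$ with the loop $e^{2\pi it}$. The action of $O(2)$ on $\Lambda\Sigma$ descends to $\tilde\Lambda$. Rotations commute with $T$, and $\iota T=T^{-1}\iota$.

The preimage $\tilde M$ of the constant loops is the disjoint union of the manifolds $M_k=T^kM_0$, $k\in\Z$. Here $M_0$ is the image of the constant loops of $\Sigma$, and it is fixed pointwise by $O(2)$.

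The homomorphism $\Lambda_0S^1\to S^1$ given by $e^{ig}\mapsto e^{i\int g}$ is $O(2)$-invariant and homotopic to evaluation at $0$. It defines an equivariant circle bundle on $\tilde\Lambda$. Denote its Euler class in $H^2_{S^1}(\tilde\Lambda)$ again by $x$. This class is $\iota$-invariant and lifts the pullback of $x$ under evaluation at $0$. Rotations act with weight $\pm k$ on the fibers over $M_k$. Hence, for a suitable choice of the sign of $e$,
\begin{equation}\label{fixed}
H^*_{S^1}(M_k)=\Z[x,e]/\big((x-ke)^{m+1}\big).
\end{equation}

\begin{lemma}\label{critical}
Each connected critical manifold $C\subset\Lambda$ of positive energy lifts to $\tilde\Lambda$, has odd index and an orientable negative bundle, and satisfies $H^{\mathrm{odd}}(C/S^1;\Q)=0$.
\end{lemma}

\begin{proof}
For some $k>0$, the $k$-fold iteration map sends $C$ into a critical manifold diffeomorphic to $SM$, which is simply connected. Iteration acts on $\pi_1(\Lambda)\cong H_2(M)\cong\Z$ as multiplication by $k$. Hence every loop in $C$ is null-homotopic in $\Lambda$, and $C$ lifts. Holonomy is defined along such a null-homotopy, so Theorem \ref{besse}(3) gives orientability. The other claims follow from items (2) and (4) of that theorem and the Thom isomorphism.
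\end{proof}

\subsection{The shortest geodesics.}
The closed geodesics of length $L$ are prime, so $S^1$ acts freely on the critical set $C_L$ that they form. The quotient $Z=C_L/S^1$ is a closed manifold, possibly disconnected. Let $e_1\in H^2(Z)$ be the Euler class of $C_L\to Z$. Let $s\geq1$ be the least integer such that $e_1^s=0$ in $H^*(Z;\Q)$.

\begin{lemma}\label{even}
The integer $s$ is even.
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the local system on $\Lambda$ with fiber $\Q$ on which $T$ acts by $-1$. It is $O(2)$-equivariant, with trivial action over $M$. The based loop space of $M$ is homotopy equivalent to $S^1\times\Omega\Sigma$, so its cohomology with coefficients in $\mathcal L$ vanishes. By the Serre spectral sequence, the same holds for $\Lambda$ and for its Borel construction. Therefore
\begin{equation}\label{twisted}
H^{*+1}_{S^1}(\Lambda,M;\mathcal L)\cong H^*(M;\Q)[e].
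\end{equation}
On the right, $\iota$ fixes $H^*(M;\Q)$ and sends $e$ to $-e$.

By Lemma \ref{critical}, $\mathcal L$ is trivial on each critical manifold, and each critical manifold of positive energy contributes only in odd degrees. All connecting maps in the Morse filtration of $(\Lambda,M)$ therefore vanish. Hence \eqref{twisted} surjects onto
\[
V=H^*_{S^1}(\Lambda',M;\mathcal L),
\]
where $\Lambda'$ is a sublevel set between the lengths $L$ and $L'$. Let $V^\pm$ be the eigenspaces of $\iota$. It follows that $V^+$ generates $V$ over $\Q[e]$ and that $V^-=eV^+$.

The Thom isomorphism identifies $V$ with $H^*(Z;\Q)$, up to an odd shift on each component, and it identifies $e$ with $\pm e_1$. No closed geodesic is a rotation of its own reverse, so $\iota$ acts freely on $Z$. Its Lefschetz number on $V$ is therefore zero. Since $V$ lies in odd degrees, $\dim V^+=\dim V^-$. Thus $e$ is injective on $V^+$.

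Choose $y\in V^+$ with $e^{s-1}y\neq0$. If $s$ were odd, then $e^{s-1}y$ would lie in $V^+$, and $e^sy$ would be nonzero. This is impossible.
\end{proof}

\subsection{Sublevel sets just above a period.}
Fix $0<\epsilon<\inj(M)/2$. For a positive multiple $N$ of $2m$, put
\[
n=N\Delta/2m,\qquad h=m(n+1),
\]
and let $X\subset\tilde\Lambda$ be the preimage of $\{E\leq(N+\epsilon)^2\}$. Its homology is a module over $\mathcal R=\Z[T,T^{-1}]$.

\begin{lemma}\label{homology}
The homology of $X$ vanishes in odd degrees and in degrees above $2h$. The module $H_{2h}(X)$ is free of rank one over $\mathcal R$. If $\Theta$ is a generator, then the classes $x^i\cap\Theta$, $0\leq i\leq m$, form a basis of a free $\mathcal R$-submodule of $H_*(X)$. The quotient by this submodule is a free abelian group of rank $(m+1)n$, annihilated by a power of $T-1$.
\end{lemma}

\begin{proof}
Let $a,b\in M$ with $d(a,b)<\epsilon$. Since $\phi_N=\Id$, a geodesic from $a$ to $b$ whose length is within $2\epsilon$ of $N$ has length $N\pm d(a,b)$. So $(N+\epsilon)^2$ is a regular value of the energy on the space of paths from $a$ to $b$. Replace the sublevel sets by compact manifolds of broken geodesics \cite[\S16]{Mi} and apply Ehresmann's theorem. Up to homotopy, these sublevel sets then form a fiber bundle over $\{(a,b)\mid d(a,b)<\epsilon\}$. In particular, evaluation at $0$ makes $\{E\leq(N+\epsilon)^2\}\subset\Lambda$ a bundle over $M$. Its fiber $F$ may be computed from a pair $a\neq b$ that is not conjugate along any geodesic.

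For such a pair, exactly one geodesic has length $N+d(a,b)$, and its index is $2mn$. All shorter geodesics have length less than $N$, and so have index at most $2mn-(2m-1)\leq2mn-3$. All longer ones have index at least $2mn$.

Thus $F$ has one cell of dimension $2mn$ and no other cell of dimension above $2mn-3$. The full path space is obtained from $F$ by attaching cells of dimension at least $2mn$. Its universal cover is homotopy equivalent to $\Omega\Sigma$, and $T$ acts trivially on the homology of this cover. The universal cover $\tilde F$ therefore has
\[
H_{2mn}(\tilde F)=\mathcal R,\qquad H_{2mi}(\tilde F)=\Z\quad(0\leq i<n),
\]
and no other homology.

The Serre spectral sequence of $\tilde F\to X\to M$ lies in even degrees, so it degenerates. Its top row $H_*(M)\otimes\mathcal R$ is a submodule of $H_*(X)$, with basis the classes $x^i\cap\Theta$. The other rows consist of $(m+1)n$ copies of $\Z$ with trivial $T$-action.
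\end{proof}

By Lemma \ref{homology}, the Gysin sequence reduces to short exact sequences
\[
0\to H_{2i}(X)\to H^{S^1}_{2i}(X)\xrightarrow{\ e\ }H^{S^1}_{2i-2}(X)\to0 .
\]
Use $e$ to identify the groups $H^{S^1}_{2i}(X)$, $i\geq h$, with a single $\mathcal R$-module $B$. It is torsion free as an abelian group. It contains $\Theta$, and the operator $z=x/e$ acts on it.

The kernels of the powers of $e$ filter $B=H^{S^1}_{2h}(X)$, with successive quotients $H_{2h-2i}(X)$. The leading term of $z^i\Theta$ for this filtration is $x^i\cap\Theta$. Consequently,
\begin{equation}\label{lattice}
B'=\bigoplus_{i=0}^m\mathcal R\,z^i\Theta\subset B,\qquad B/B'\cong\Z^{(m+1)n},
\end{equation}
and $B/B'$ is annihilated by a power of $T-1$.

\subsection{The top class as a rational function.}
Let $\mathcal P$ be the group of rational functions with basis $(z-k)^{-l}$, where $k\in\Z$ and $1\leq l\leq m+1$. For $i\geq m$, equation \eqref{fixed} gives $H^{2i}_{S^1}(M_k)=e^i\,\Z[z]/((z-k)^{m+1})$. Pairing by the residue at $k$ therefore identifies $H^{S^1}_{2i}(\tilde M)$ with $\mathcal P$. Under this identification:
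\begin{itemize}
\item $T$ acts by $g(z)\mapsto g(z-1)$, so $\mathcal P$ is free over $\mathcal R$ with basis $z^{-1},\dots,z^{-m-1}$;
\item the operator $z$ acts by multiplication, followed by removal of the polynomial part;
\item $\iota$ acts by $g(z)\mapsto\pm g(-z)$.
\end{itemize}

There are finitely many critical levels in $X\setminus\tilde M$, and the isotropy groups there are finite. Hence $H^{S^1}_i(X,\tilde M)$ is torsion for large $i$. The exact sequence of the pair gives
\begin{equation}\label{local}
\mathcal P\subset B\subset\mathcal P\otimes\Q,\qquad B/\mathcal P\cong H^{S^1}_{2i}(X,\tilde M)\quad\text{for large }i.
\end{equation}
Let $Q(z)\in\mathcal P\otimes\Q$ be the rational function corresponding to $\Theta$.

\begin{lemma}\label{formula}
There are an integer $c\neq0$ and concentric intervals $[\alpha_1,\beta_1]\supset\dots\supset[\alpha_{m+1},\beta_{m+1}]$ with integer endpoints such that
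\[
Q(z)=c\prod_{l=1}^{m+1}\ \prod_{k=\alpha_l}^{\beta_l}\frac1{z-k},\qquad\sum_{l=1}^{m+1}(\beta_l-\alpha_l)=(m+1)n .
\]
\end{lemma}

\begin{proof}
\emph{Decay at infinity.} The class $x^{m+1}$ vanishes in ordinary cohomology. By the Gysin sequence, $x^{m+1}=ey$ for some $y\in H^{2m}_{S^1}(X)$. For $0\leq a\leq n$ and $0\leq b\leq m$, the class $y^ax^be^{h-ma-b}$ has degree $2h$. It restricts to $e^hz^{(m+1)a+b}$ on every $M_k$. Its value on $\Theta$ is therefore the sum of all residues of $z^{(m+1)a+b}Q$.

Since $e\cap\Theta=0$, this value vanishes unless $(a,b)=(n,m)$. In that case it is an integer $c$. Hence, as $z\to\infty$,
\begin{equation}\label{decay}
Q(z)=c\,z^{-(m+1)(n+1)}+O\big(z^{-(m+1)(n+1)-1}\big).
\end{equation}
In particular, $z^i\Theta$ corresponds to $z^iQ$ for $0\leq i\leq m$.

\emph{Number of poles.} The coordinates of the functions $z^iQ$ in the basis $z^{-l}$ form the square matrix
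\[
W_{il}(T)=\sum_kT^k\Res_{z=k}\,(z-k)^{l-1}z^iQ(z),\qquad0\leq i\leq m,\quad1\leq l\leq m+1 .
\]
By \eqref{lattice} and \eqref{local}, its cokernel over $\Q[T,T^{-1}]$ has dimension $(m+1)n$ over $\Q$. So $\det W\neq0$, and the highest and lowest exponents of $T$ in $\det W$ differ by $(m+1)n$.

Let $\mu_k$ be the order of the pole of $Q$ at $k$. Let $\alpha_l$ and $\beta_l$ be the least and greatest $k$ with $\mu_k\geq l$. These exist because no column of $W$ vanishes. Column $l$ involves only exponents in $[\alpha_l,\beta_l]$. The coefficient of $T^{\sum\alpha_l}$ in $\det W$ is thus the determinant of the $m+1$ functionals
\[
g\longmapsto\Res_{z=\alpha_l}\,(z-\alpha_l)^{l-1}g(z)Q(z)
\]
on polynomials of degree at most $m$.

If exactly $r>0$ indices $l$ have $\alpha_l=k$, then these indices are $\mu_k-r+1,\dots,\mu_k$. The corresponding functionals are related to $g(k),g'(k),\dots,g^{(r-1)}(k)$ by an invertible triangular matrix. By Hermite interpolation, the determinant is nonzero. The same argument shows that the coefficient of $T^{\sum\beta_l}$ is nonzero. Hence $\sum(\beta_l-\alpha_l)=(m+1)n$, and
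\[
\sum_k\mu_k\leq\sum_l(\beta_l-\alpha_l+1)=(m+1)(n+1).
\]
Compare this with \eqref{decay}. Since $Q\neq0$, equality must hold and the numerator of $Q$ must be the constant $c\neq0$. This proves the product formula.

\emph{Symmetry.} The class $\iota\Theta$ also generates $H_{2h}(X)$, so $\iota\Theta=\pm T^k\Theta$ for some $k$. Thus $Q(-z)=\pm Q(z-k)$, and the intervals have a common midpoint.
\end{proof}

\subsection{Denominators.}
Let $\nu=\nu(N,p)\geq0$ be the least integer such that all partial fraction coefficients of $p^\nu Q$ are $p$-integral.

Let $\mathcal O$ be the localization of $\mathcal R$ at the prime ideal $(p)$. The element $T-1$ is a unit of $\mathcal O$, so \eqref{lattice} gives
\begin{equation}\label{gen}
B\otimes_{\mathcal R}\mathcal O=\bigoplus_{i=0}^m\mathcal O\,z^iQ .
\end{equation}
A Laurent polynomial over $\Q$ lies in $\mathcal O$ exactly when its coefficients are $p$-integral, and multiplication by $z$ preserves $p$-integrality of partial fraction coefficients. Therefore $p^\nu$ is the least power of $p$ that annihilates $(B/\mathcal P)\otimes_{\mathcal R}\mathcal O$.

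\begin{lemma}\label{torsion}
Let $N\to\infty$ through multiples of $2m$, and let $p=p(N)$ be primes with $p/N\to\tau$. Then, for large $N$,
\[
\nu=0\quad\text{if }\tau>1/L,\qquad\qquad\nu=s\quad\text{if }1/L'<\tau<1/L .
\]
\end{lemma}

\begin{proof}
Compute $H^{S^1}_*(X,\tilde M)\otimes_{\mathcal R}\mathcal O$ from the Morse filtration. By Lemma \ref{critical}, a critical manifold $C$ contributes $H^{S^1}_{*-\ind C}(C;\Z_{(p)})\otimes\mathcal O$. This vanishes in large degrees unless some isotropy group on $C$ has order divisible by $p$. Such isotropy occurs only at the $p$-fold iterate of a closed geodesic of length at most $N/p$. If $\tau>1/L$, there is no such geodesic, and $\nu=0$ by \eqref{local}.

Suppose that $1/L'<\tau<1/L$. Then $L<N/p<L'$ for large $N$, and only the critical level of length $pL$ contributes. The number $1/L$ is an integer, and it is prime to $p$ for large $N$. Hence $\Fix(\phi_{pL})=\Fix(\phi_L)$. The critical set at this level is thus $C_L$, with $S^1$ acting through the $p$-th power map. Its Borel construction is a circle bundle over $Z\times\CP^\infty$ whose Euler class is $e_1-pe$, up to the signs of $e$ and $e_1$.

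For large $p$, the module $H=H_*(Z;\Z_{(p)})$ is free and lies in even degrees. Moreover, $e_1^s$ acts on $H$ as zero, and $e_1^{s-1}$ acts nontrivially modulo $p$. By the Gysin sequence, the circle bundle has homology $H/(p-e_1)H$ in each large odd degree. All indices are odd, so \eqref{local} gives
\[
(B/\mathcal P)\otimes_{\mathcal R}\mathcal O\cong\big(H/(p-e_1)H\big)\otimes\mathcal O .
\]
Since $(p-e_1)^{-1}=\sum_{i=0}^{s-1}p^{-i-1}e_1^i$, the least power of $p$ annihilating this module is $p^s$.
\end{proof}

\begin{lemma}\label{long}
$L\Delta\geq2m$.
\end{lemma}

\begin{proof}
Put $\lambda_l=\beta_l-\alpha_l$. By Lemma \ref{formula}, the numbers $\lambda_1/N\geq\dots\geq\lambda_{m+1}/N\geq0$ have mean $\Delta/2m$. Pass to a subsequence of $N$ along which $\lambda_l/N\to\sigma_l$ for each $l$. By the prime number theorem, each $\tau>0$ is a limit of ratios $p/N$ along this subsequence.

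If $\tau>\sigma_1$, then for large $N$ no two poles of $Q$ are congruent modulo $p$. Since $c$ is an integer, $\nu=0$. As $s>0$, Lemma \ref{torsion} implies that $1/L\leq\sigma_1$. It remains to prove that $\sigma_1=\Delta/2m$.

Suppose instead that $\sigma_1>\Delta/2m$. Let $\mu$ be the number of indices $l$ with $\sigma_l=\sigma_1$. Then $1\leq\mu\leq m$. Choose $\tau\neq1/L$ with
\[
\max\{1/L',\ (\sigma_1+\sigma_{\mu+1})/2\}<\tau<\sigma_1 .
\]
For large $N$,
\[
(\lambda_1+\lambda_{\mu+1})/2<p<\lambda_\mu,\qquad p>2m+2 .
\]
Call two distinct poles of $Q$ \emph{partners} if they are congruent modulo $p$. Since $2p>\lambda_1$, partners differ by exactly $p$, and a pole has at most one partner. A pole with a partner lies at distance at least $p-\lambda_1/2>\lambda_{\mu+1}/2$ from the common midpoint of the intervals. Its order is therefore at most $\mu$. The poles $\alpha_\mu$ and $\alpha_\mu+p$ are partners, and both have order exactly $\mu$.

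At a pole without a partner, the Laurent coefficients of $Q/c$ are $p$-integral. This applies to every pole of order $m+1$. By \eqref{gen}, the $z^{-m-1}$-coordinate of each element of $B\otimes_{\mathcal R}\mathcal O$ therefore lies in $c\,\mathcal O$. Since $z^{-m-1}\in B$, the prime $p$ does not divide $c$.

At a pole $k$ with partner $k'$, write
\[
Q(z)=g(z)(z-k)^{-\mu_k}(z-k')^{-\mu_{k'}},
\]
where $g$ is a unit of $\Z_{(p)}[[z-k]]$. Expand the last factor in powers of $z-k$. Every coefficient of the principal part then has $p$-adic valuation at least $-(\mu_k+\mu_{k'}-1)$. The residue attains this value, because its only term of lowest valuation is
\[
g(k)\binom{-\mu_{k'}}{\mu_k-1}(k-k')^{-(\mu_k+\mu_{k'}-1)}
\]
and the binomial coefficient is prime to $p$.

It follows that $\nu=2\mu-1$. But $\nu\in\{0,s\}$ by Lemma \ref{torsion}, and $s$ is even by Lemma \ref{even}. This is a contradiction.
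\end{proof}

\begin{proof}[Proof of Proposition \ref{zoll}]
Since $H_1(\Lambda,M)\neq0$, there is a nonconstant closed geodesic $\gamma$ of index at most one. All indices are odd, so $\ind(\gamma)=1$. Let $\ell$ be its length. Lemmas \ref{long} and \ref{bott} give
\[
2m\leq L\Delta\leq\ell\Delta\leq\ind(\gamma)+2m-1=2m .
\]
Hence $\ell=L$, and the linearized Poincar\'e map of $\gamma$ is the identity. The component of $\Fix(\phi_L)$ through $\dot\gamma(0)$ then has full dimension, so $\phi_L=\Id$. Every prime geodesic therefore has length $L$. These geodesics form a connected critical manifold containing $\gamma$, so all of them have index one.
\end{proof}

\section{Spherical rank at least $d-2$}\label{sec:corank}

\begin{proposition}\label{corank}
A simply connected manifold $M$ with $d\geq3$, $\sec\geq1$, and spherical rank at least $d-2$ is isometric to the unit sphere or to $\CP^{d/2}$ with holomorphic curvature $4$.
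\end{proposition}

For the rest of this section, assume that $M$ satisfies these hypotheses and that $\sec\not\equiv1$. Then $d=2m\geq4$, and Theorem \ref{sss} applies. Let $R_1$ be the curvature tensor of constant curvature one. For a $2$-form $\omega$, define an algebraic curvature tensor by
\[
R_\omega(x,y,z,u)=\omega(y,z)\omega(x,u)-\omega(x,z)\omega(y,u)-2\omega(x,y)\omega(z,u).
\]

\begin{lemma}\label{tensor}
There is a smooth choice of $A_p\in[A_p]$ such that $\omega=\langle A\,\cdot\,,\cdot\rangle$ satisfies $R=R_1+R_\omega$.
\end{lemma}

\begin{proof}
Fix $p$ and a representative $A$. For $v\neq0$, the quadratic form $w\mapsto(R-R_1)(v,w,w,v)$ is nonnegative and has kernel $(Av)^\perp$. It thus equals $k(v)\langle Av,w\rangle^2$ for some $k(v)>0$. By symmetry, $k(v)=k(w)$ whenever $\langle Av,w\rangle\neq0$. Any two nonzero vectors $v$ admit a common such $w$, so $k$ is constant.

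Rescale $A$ so that $k=3$. Then $R-R_1$ and $R_\omega$ have the same sectional curvatures, so they agree. This determines $A$ smoothly up to sign. The sign can be chosen globally because $M$ is simply connected.
\end{proof}

\begin{lemma}\label{derivative}
There is a smooth function $u$ on $M$ such that $\theta=\dd u$ satisfies
\begin{equation}\label{nabla}
(\nabla_x\omega)(y,z)=\theta(x)\omega(y,z)+\theta(y)\omega(x,z)+\theta(z)\omega(y,x).
\end{equation}
Moreover, $e^u\omega$ is a symplectic form.
\end{lemma}

\begin{proof}
The spaces $D_{\dot\gamma}$ are parallel along each geodesic $\gamma$. So are the lines spanned by $A\dot\gamma$. Hence $(\nabla_vA)v=2\theta(v)Av$ for some scalar $\theta(v)$. The map $v\mapsto A^{-1}(\nabla_vA)v=2\theta(v)v$ is a quadratic polynomial, so $\theta$ is a smooth $1$-form.

Let $\eta(x,y,z)$ be the left side of \eqref{nabla} minus the right side. It is skew in $y,z$ and vanishes when $x=y$, so it is a $3$-form.

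Differentiate $R=R_1+R_\omega$. The right side of \eqref{nabla} contributes to $(\nabla_xR)(y,z,a,b)$ the terms
\begin{align*}
2\theta(x)R_\omega(y,z,a,b)&+\theta(y)R_\omega(x,z,a,b)+\theta(z)R_\omega(y,x,a,b)\\
&+\theta(a)R_\omega(y,z,x,b)+\theta(b)R_\omega(y,z,a,x).
\end{align*}
Their cyclic sum over $x,y,z$ vanishes, by skew-symmetry and the first Bianchi identity. The second Bianchi identity therefore reduces to
\[
\sum_{\mathrm{cyc}(x,y,z)}\big[\eta(x,y,a)\omega(z,b)-\eta(x,y,b)\omega(z,a)+\omega(y,z)\eta(x,a,b)\big]+3\eta(x,y,z)\omega(a,b)=0 .
\]
Setting $a=z$ and $b=x$ gives $6\eta(x,y,z)\omega(z,x)=0$ for all $x,y,z$. Since $\omega\neq0$, it follows that $\eta=0$.

Equation \eqref{nabla} implies $\nabla_x(\omega^m)=(m+1)\theta(x)\omega^m$. Orient $M$ by $\omega^m$ and write $\omega^m=e^{(m+1)u}\,\dd\mathrm{vol}$. Then $\theta=\dd u$. Finally, the cyclic sum of \eqref{nabla} is $\dd\omega=-\theta\wedge\omega$, so $e^u\omega$ is closed.
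\end{proof}

\begin{lemma}\label{ode}
The function $f=e^{-2u}$ satisfies $f'''+4f'=0$ along unit speed geodesics. Moreover, for every $v\in SM$,
\begin{equation}\label{hessian}
(\nabla_v\theta)(v)-\theta(v)^2=1-|Av|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The form $\omega$ is nondegenerate on $D_v$, which has dimension $d-2\geq2$. Choose $w,z\in D_v$ with $\omega(w,z)=1$. Recall that $\omega(v,w)=\omega(v,z)=0$. By \eqref{nabla},
\[
(\nabla_v\omega)(v,w)=(\nabla_v\omega)(v,z)=0,\qquad(\nabla_v\omega)(w,z)=(\nabla_w\omega)(v,z)=\theta(v).
\]
Differentiating \eqref{nabla} once more gives
\[
(\nabla^2_{v,w}\omega)(v,z)=(\nabla_v\theta)(v)+\theta(v)^2,\qquad(\nabla^2_{w,v}\omega)(v,z)=2\theta(v)^2 .
\]
By the Ricci identity and Lemma \ref{tensor}, the difference of these two quantities is
\[
-\omega(R(v,w)v,z)-\omega(v,R(v,w)z)=\omega(w,z)-R(v,w,z,Av)=1-|Av|^2 .
\]
This proves \eqref{hessian}.

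Along a geodesic, put $\rho=|A\dot\gamma|^2$. Then $\rho'=4u'\rho$, and $u''=u'^2+1-\rho$ by \eqref{hessian}. Hence $f''=2(u'^2-1+\rho)f$, and
\[
f'''=4u'(u''-u'^2+1+\rho)f=8u'f=-4f' .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{corank}]
If $f$ is constant, then $\omega$ is parallel by \eqref{nabla}, and $|Av|=1$ by \eqref{hessian}. So $A$ is a K\"ahler structure, and by Lemma \ref{tensor} its holomorphic curvature is $4$.

If $f$ is not constant, join a maximum point of $f$ to a minimum point by a minimizing geodesic. By Lemma \ref{ode}, $f'=b\sin(2t)$ along it, with $b\neq0$. This derivative vanishes at the endpoint, so the geodesic has length at least $\pi/2$. Lemma \ref{derivative} gives $b_2(M)\neq0$, and Theorem \ref{diameter} completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{A} and \ref{B}}\label{sec:proofs}

The next lemma turns an upper bound on the index into a lower bound on the rank.

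\begin{lemma}\label{raise}
Let $M$ have $\sec\geq1$, $\sec\not\equiv1$, and positive spherical rank. Suppose that all prime geodesics have the same length $\ell$ and have index at most $\lambda$, where $\lambda\leq d-1$. Then $\ell=\pi$, and the spherical rank is at least $d-1-\lambda$. Moreover, $P_\pi w=-w$ for all $w\in D_v$.
\end{lemma}

\begin{proof}
Since $\phi_\ell=\Id$, all normal Jacobi fields are $\ell$-periodic. Apply this to $\sin(t)P_tw$ with $0\neq w\in D_v$ to get $\sin\ell=0$. By Proposition \ref{periodic}, $\ell\in\{\pi,2\pi\}$.

The index form on normal fields satisfies $I(Y,Y)\leq\int_0^\ell(|Y'|^2-|Y|^2)$, with equality only if $Y(t)\in E_{\dot\gamma(t)}$ for all $t\in[0,\ell]$. If $I$ is negative semidefinite on a space of fields vanishing at $0$ and $\ell$, then its kernel on that space has codimension at most $\lambda$.

Suppose that $\ell=2\pi$. Consider the fields $\sin(t/2)P_tw_1+\sin(t)P_tw_2$, with $w_1,w_2\in v^\perp$. On this space $I\leq0$, and a field in the kernel has $w_1=0$ and $w_2\in E_v$. The kernel has dimension at least $2(d-1)-\lambda\geq d-1$. So $E_v=v^\perp$ for all $v$, contrary to hypothesis.

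Thus $\ell=\pi$. Consider the fields $\sin(t)P_tw$, with $w\in v^\perp$. Again $I\leq0$, and the kernel has dimension at least $d-1-\lambda$. For $w$ in the kernel, $P_tw\in E_{\dot\gamma(t)}$ on $[0,\pi]$, so $\sin(t)P_tw$ is a Jacobi field on that interval. Periodicity of its derivative gives $P_\pi w=-w$. Hence $P_tw\in E_{\dot\gamma(t)}$ for all $t$, that is, $w\in D_v$. Conversely, every $w\in D_v$ lies in the kernel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Replace $M$ by its universal cover, which is closed by Myers' theorem. By Proposition \ref{periodic}, all geodesics are closed. Since $H_2(M)=\pi_2(M)\neq0$ and $d\geq3$, Theorem \ref{besse}(1) shows that $M$ has the integral cohomology ring of $\CP^m$ with $m\geq2$. In particular, $\sec\not\equiv1$.

By Proposition \ref{zoll}, all prime geodesics have the same length and index one. Lemma \ref{raise} shows that the spherical rank is at least $d-2$. Now apply Proposition \ref{corank}.
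\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that $M$ is not symmetric. Then $d\geq3$, since a surface of positive spherical rank has constant curvature. Proposition \ref{periodic} gives $\phi_{2\pi}=\Id$. By Proposition \ref{corank}, the spherical rank is less than $d-2$, and so $d\geq4$. Theorem \ref{A} gives $\pi_2(M)=0$. By Theorem \ref{besse}(1), either alternative (1) holds or $M$ is a homotopy sphere.

In the second case $M$ is homeomorphic to a sphere, by the theorems of Smale and Freedman. By Theorem \ref{besse}(5), its prime geodesics have a common length. They form a connected critical manifold, whose index is the least index of any nonconstant closed geodesic \cite{Bo}. The first nonzero group of $H^*_{S^1}(\Lambda,M;\Q)$ lies in degree $d-1$, and $\Lambda$ is simply connected. So this index equals $d-1$, by items (3) and (4) of Theorem \ref{besse}. By Lemma \ref{raise}, the common length is $\pi$.

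Suppose that $\sec<9$. Cut a prime geodesic $\gamma_v$ into three arcs of length $\pi/3$. By Rauch's theorem, no arc contains a pair of conjugate points. The continuous periodic normal fields that are Jacobi on each arc then form a space of dimension $3(d-1)$. On it, the index form has the same index $d-1$ and the same nullity $2(d-1)$ as on all periodic normal fields. It is therefore negative semidefinite there.

Now take a unit vector $w\in D_v$, so that $P_\pi w=-w$. The broken Jacobi fields of the form $g(t)P_tw$, with $g(\pi)=-g(0)$, span a three-dimensional subspace. On this subspace the index form is $\int_0^\pi(g'^2-g^2)$. By Wirtinger's inequality, this is positive unless $g$ is a linear combination of $\sin t$ and $\cos t$. So the index form takes a positive value, which is a contradiction. Alternative (2) follows.
\end{proof}

\begin{remark}
Suppose that $M$ is as in alternative (1) of Theorem \ref{B} and satisfies Berger's conjecture. The index of its prime geodesics is then $3$ or $7$. By Lemma \ref{raise}, they have length $\pi$, and the spherical rank is at least $d-4$ in the quaternionic case and at least $8$ in the Cayley case. These are the ranks of the symmetric models. The analogue of Proposition \ref{corank} for these ranks is not proved here.
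\end{remark}

\end{document}
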